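# Fluctuations of spherical spin glasses with finitely many steps of replica symmetry breaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of every spherical mixed $p$-spin model whose Parisi measure has finitely many atoms and is nondegenerate. The overlap array converges to that of a Ruelle cascade, and the overlaps and magnetizations obey a joint central limit theorem with explicit covariance. At zero field, the log partition function, centered by the Parisi formula and an explicit logarithmic correction, converges to the logarithm of a stable variable plus an independent Gaussian. No genericity, parity or smallness assumption is made.

## 1. Results

Let $\mathbb S$ be the unit sphere of $\mathbb R^N$, with uniform probability measure $d\sigma$. Fix a unit vector $\mathbf n$, a field $h\ge0$, and a nonzero mixture $\xi(t)=\sum_{p\ge2}\gamma_p^2t^p$ with $\xi(2)<\infty$. The temperature is absorbed in $\xi$. Let $H$ be the Gaussian field on the unit ball with
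$$\mathbb EH(x)=Nh\,\mathbf n\cdot x,\qquad \operatorname{Cov}(H(x),H(x'))=N\xi(x\cdot x').$$
Put $Z_N=\int_{\mathbb S}e^Hd\sigma$. Let $\sigma^1,\sigma^2,\dots$ be independent samples from the Gibbs measure $e^Hd\sigma/Z_N$, with overlaps $R_{ll'}=\sigma^l\cdot\sigma^{l'}$.

For a probability measure $\nu$ on $[0,\hat q]$, $\hat q<1$, let $\chi(t)=\int_t^1\nu([0,s])ds$. The Parisi formula [23, 8] says that $N^{-1}\log Z_N$ converges to
$$P=\min_\nu\frac12\Big\{h^2\chi(0)+\int_0^1\xi''\chi+\int_0^{\hat q}\frac1\chi+\log(1-\hat q)\Big\}.$$
The minimizer $\nu$ is characterized by being supported on the global maxima of
$$f(s)=\xi(s)+h^2s-\int_0^s\!\!\int_0^t\chi(r)^{-2}\,dr\,dt .$$

**Definition.** The model is *strictly $k$-RSB* ($k\ge0$) if $\operatorname{supp}\nu=\{q_0<\dots<q_k\}$, these are the only global maxima of $f$, and $f''(q_j)<0$ for all $j$.

We assume this throughout. Set $q_{k+1}=1$, $\chi_j=\chi(q_j)$, $\mu=h\chi_0$ and $m_j=\nu([0,q_{j-1}])$, so that $0<m_1<\dots<m_{k+1}=1$. Since $f'(0)=h^2$ and $f$ is strictly concave on $[0,q_0]$, we have $q_0=0$ exactly when $h=0$. Call the model *symmetric* if $h=0$, $\xi$ is even and $k\ge1$.

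**Theorem 1 (free energy).** Let
$$\mathcal F_N=\log Z_N-NP+\Big(\sum_{j=1}^k\frac1{2m_j}\Big)\log N .$$
If $h=0$, there is a constant $c=c(\xi)$ such that
$$\mathcal F_N\ \xrightarrow{d}\ c+\log\mathcal S_{m_1}+\mathcal N(0,\mathsf v).$$
The two variables are independent, $\mathbb Ee^{-t\mathcal S_m}=e^{-t^m}$, and
$$\mathsf v=-\frac12\sum_{i,j=0}^k\omega_i\omega_j\log\big(1-\xi''(0)\chi_i\chi_j\big),\qquad \omega_0=\frac1{m_1},\quad\omega_j=\frac1{m_{j+1}}-\frac1{m_j}.$$
If $h>0$, let $\mathbb S_0=\{x:|x|^2=q_0,\ x\cdot\mathbf n=\mu\}$. Then $\mathcal F_N-(\max_{\mathbb S_0}H-Nq_0/\chi_0)$ converges in law.

To describe the overlaps, sample $n$ leaves from the Ruelle probability cascade with parameters $m_1,\dots,m_k$ (see [17]). Attach to each sample its own new child at depth $k+1$. Write $v^l_0,\dots,v^l_{k+1}$ for the $l$-th path, and $i(l,l')\le k$ for the depth of the last common vertex of two paths.

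Section 2 defines explicit vectors $x_j$, a space $W$ of dimension at most $k+2$, quadratic forms $K_j$ and $\Gamma_0$ on $W$, and numbers $\varsigma_{uv}$. Given the tree, take the following independent centered Gaussians:

- a scalar $\mathsf r_{uv}$ of variance $\varsigma_{uv}$ for each pair of incomparable vertices;
- a vector $\mathsf w_v\in W$ for each vertex, with covariance $K_1^{-1}\Gamma_0K_1^{-1}$ at the root, $(K_j^{-1}-K_{j+1}^{-1})/m_j$ at depth $1\le j\le k$, and $K_{k+1}^{-1}$ at depth $k+1$.

With $\Delta_j=q_j-q_{j-1}$ and $i=i(l,l')$, put
$$w^l=\sum_{j=0}^{k+1}\mathsf w_{v^l_j},\qquad \Xi_{ll'}=x_i\cdot(w^l+w^{l'})+\sum_{j,j'>i}\sqrt{\Delta_j\Delta_{j'}}\ \mathsf r_{v^l_jv^{l'}_{j'}} .$$

**Theorem 2 (overlaps).** Let $\bar R_{ll'}$ be the point of $\{\pm q_0,\dots,\pm q_k\}$ nearest to $R_{ll'}$. Under the joint law of the disorder and the replicas,
$$\big(\bar R_{ll'},\ \sqrt N(R_{ll'}-\bar R_{ll'})\big)_{l<l'\le n}\ \xrightarrow{d}\ \big(q_{i(l,l')},\ \Xi_{ll'}\big)_{l<l'\le n}.$$
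In the symmetric case, the $(l,l')$ entry of the limit is multiplied by $\epsilon_l\epsilon_{l'}$, where the $\epsilon_l$ are independent fair signs. If $h>0$, then $\sqrt N(\sigma^l\cdot\mathbf n-\mu)\to w^l\cdot\mathbf n$ jointly with the above.

**Scope.** The case $k=0$ is the whole strictly replica symmetric region, with any field. The pure model $\xi=\beta^2t^p$, $p\ge3$, $h=0$, is covered at *every* $\beta\ne\beta_c$. Indeed, $f''$ has the sign of the strictly concave function $\chi-(\xi'')^{-1/2}$, so $f$ has at most one maximum besides $0$, and that maximum is nondegenerate. Strictly $k$-RSB models exist for every $k$ (Section 8). We do not treat phase boundaries or full RSB, and we do not evaluate the constant $c$.

### Previous work

Panchenko [15] computed the limiting covariance of overlaps and magnetizations at very high temperature and small field, and stopped short of a central limit theorem. For the Ising SK model such a theorem is known at high temperature [11], and now in the whole de Almeida–Thouless region [24]. Random matrix theory gives detailed results for the spherical 2-spin model [2, 14]. In all these cases the Parisi measure has one atom.

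With replica symmetry breaking, the finest results concern pure models. Subag and Zeitouni [22] found the extremal process of critical values. For sufficiently large $\beta$, Subag [19] proved that the Gibbs measure splits into bands around critical points, and that $\log Z_N$ is tight after a logarithmic correction. Ben Arous, Subag and Zeitouni [4] obtained the band picture for nearly pure mixtures at large $\beta$.

For general $k$, Huang and Sellke [12] constructed a tree of near-optimal states, and Dembo and Subag [10] described Gibbs samples of generic models through chains of critical points. These results, like the convergence of generic overlap arrays [17], are at leading order. See [21] for a recent survey.

To my knowledge, neither limit law above was known for any mixed $p$-spin model at positive temperature with $k\ge1$. Theorem 1 has a classical counterpart for the generalized random energy model [6].

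### Method

We prove that nested critical points converge to a marked Poisson cascade. We use the multi-level Kac–Rice idea of [10], the level decomposition and slice bound of [12], and the uniform concentration argument of [20]. The new ingredients are:

- sharp Kac–Rice asymptotics for arbitrary trees (Section 3);
- a chaos argument that separates different branches (Lemma 7);
- a transfer of geometric facts to all Palm measures, which avoids multi-replica Guerra bounds (Lemma 9);
- Guerra's interpolation restricted to a disorder-dependent set, which removes genericity (Section 6);
- a stability identity that controls the tails (Lemma 3).

## 2. Preliminaries

"With high probability" (w.h.p.) means with probability tending to one. An event is *overwhelming* if its complement has probability at most $e^{-cN}$ for some $c>0$ and all large $N$.

### Constants

Define
$$a_j=\xi''(q_j),\quad b_j=\xi'(q_j)-\xi'(q_{j-1}),\quad \kappa_j=\chi_{j-1}\chi_j,\quad\theta_j=\chi_{j-1}+\chi_j .$$
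Note that $\chi_{j-1}-\chi_j=m_j\Delta_j$ and $\chi_{k+1}=0$. For $0\le j\le k$, let $\lambda_j=\chi_j^{-2}-a_j>0$ and $B_j=\chi_j^{-1}+a_j\chi_j$. If $k\ge1$, then $\xi$ is not quadratic, because $f''$ is positive somewhere in $(q_0,q_1)$ and negative at $q_1$. The $a_j$ are then strictly increasing.

For $1\le j\le k+1$, let $\xi_j(t)=\xi(q_{j-1}+t)-\xi(q_{j-1})-\xi'(q_{j-1})t$. Strictness gives, for $0<t<\Delta_j$,
$$f_j(t):=f(q_{j-1}+t)-f(q_{j-1})=\xi_j(t)+\frac{t}{m_j\chi_{j-1}}+\frac1{m_j^2}\log\Big(1-\frac{m_jt}{\chi_{j-1}}\Big)<0.\tag{2.1}$$
For $1\le j\le k$, the equations $f_j'(\Delta_j)=f_j(\Delta_j)=0$ read
$$b_j=\frac{\Delta_j}{\kappa_j},\qquad E_j:=\frac1{m_j}\log\frac{\chi_{j-1}}{\chi_j}=m_j\xi_j(\Delta_j)+\chi_jb_j.\tag{2.2}$$
Put $E_0=q_0/\chi_0$, $E_{k+1}=\frac12\xi_{k+1}(\Delta_{k+1})$ and $\bar E_j=E_0+\dots+E_j$. Then $P=\bar E_{k+1}+\frac12\log\chi_k$.

Set $m_0=a_{-1}=0$. If $h>0$, also set $\chi_{-1}=\chi_0$, $\Delta_0=q_0-\mu^2$ and $b_0=\xi'(q_0)$. Then $f'(q_0)=0$ says that $b_0=\Delta_0/\kappa_0$. If $h=0$, all terms below involving $\Delta_0$, $b_0$ or $w\cdot\mathbf n$ are omitted.

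For incomparable vertices $u,v$ of depths $j,j'$ whose last common ancestor has depth $i$, let
$$\Pi_{uv}=\prod_{\alpha\in\{j-1,j\}}\ \prod_{\alpha'\in\{j'-1,j'\}}(1-a_i\chi_\alpha\chi_{\alpha'}),\qquad \varsigma_{uv}=\frac{1-a_i^2\kappa_j\kappa_{j'}}{\Pi_{uv}}.$$
Every factor is positive because $\lambda_i>0$.

### Quoted results

A *level-$j$ field* is a centered Gaussian field with covariance $N\xi_j(y\cdot y')$ in dimension $N-O(1)$, considered on the sphere $|y|^2=\Delta_j$. We use Gaussian concentration and isoperimetry freely, together with the following facts.

**(F1)** Overwhelmingly $\|H\|_{C^3}\le CN$, with derivatives measured in operator norm on the unit ball (see [4]). A function of Cameron–Martin norm $t\sqrt N$ has $C^3$ norm at most $CtN$. The same holds for level fields.

**(F2)** [23, 8, 9]. Let $F$ be centered with covariance $N\zeta(y\cdot y')$ on $|y|^2=\varrho$, where the mixture $\zeta$ may have a linear term. Let $\psi$ be nonincreasing, concave and piecewise linear on $[0,\varrho]$. If $\psi>0$, then
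$$\tfrac1N\mathbb E\max F\le\tfrac12\Big[\zeta'(0)\psi(0)+\int_0^\varrho(\zeta''\psi+1/\psi)\Big]+o(1).$$
If instead $\psi(s)=\varrho-s$ on $[\hat s,\varrho]$, then
$$\tfrac1N\mathbb E\log\!\int e^F+\tfrac12\log\varrho\le\tfrac12\Big[\zeta'(0)\psi(0)+\int_0^\varrho\zeta''\psi+\int_0^{\hat s}1/\psi+\log(\varrho-\hat s)\Big]+o(1).$$
By (2.1) and the Parisi formula, a level-$(k+1)$ field has free energy $E_{k+1}$.

**(F3)** [12, main theorem, applied to $\xi_j$ on the sphere $|y|^2=1-q_{j-1}$]. Fix $1\le j\le k$, $n$ and $\varepsilon>0$. Overwhelmingly, a level-$j$ field has $n$ points with values at least $N(E_j-\varepsilon)$ and pairwise inner products in $[-\varepsilon,\varepsilon]$.

**(F4)** [3, Theorems 1.1 and 1.2]. Let $h>0$. Since $a_0\Delta_0<b_0$, the expected number of critical points of $H$ on $\mathbb S_0$ tends to $2$. At the maximizer, $H/N\to E_0$ and the Lagrange multiplier of $H/N$ tends to $B_0$, in probability. The spherical Hessian of $H/N$ there is w.h.p. uniformly negative definite. In particular, superlevel sets are w.h.p. connected, so points within $o(N)$ of the maximum are within $o(1)$ of the maximizer.

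**(F5)** [13, 5]. Let $M$ be a GOE matrix of size $N-O(1)$ with off-diagonal variance $a/N$. For smooth Lipschitz $g$, the difference between $\operatorname{tr}g(M)$ and $N$ times the semicircle average of $g$ has bounded exponential moments of every order. If $\chi>0$, $a\chi^2<1$ and $z=\chi^{-1}+a\chi$, the logarithmic potential $\phi_a$ of the semicircle law satisfies
$$\phi_a(z)=\tfrac12a\chi^2-\log\chi,\qquad\phi_a'(z)=\chi,\qquad\phi_a''(z)=-(\chi^{-2}-a)^{-1}.$$
For finitely many entrywise correlated, jointly Gaussian GOE matrices, the variables
$$-\tfrac12\log|\det(1+a\chi^2-\chi M)|+Na\chi^2/4$$
are asymptotically jointly Gaussian. Each limiting mean depends only on $(a,\chi)$. If two matrices have entry covariance $(a'+o(1))/N$, the limiting covariance is $-\frac12\log(1-a'\chi\chi')$. (The joint statement is in [5] for polynomials, and the Gaussian Poincaré inequality extends it.)

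### The quadratic forms

Let $\mathbb V$ be a Euclidean space with orthogonal basis $y_1,\dots,y_{k+1}$, together with $\mathbf n$ and $y_0$ if $h>0$. Here $|y_j|^2=\Delta_j$ and $|\mathbf n|=1$. Let $x_0=\mu\mathbf n+y_0$ (or $0$ if $h=0$) and $x_j=x_{j-1}+y_j$. Let $P_j$ be the projection that removes $y_{j+1},\dots,y_{k+1}$. For $w\in\mathbb V$, write
$$r_j=w\cdot x_j,\quad s_j=w\cdot y_j,\quad d_j=a_jr_j-a_{j-1}r_{j-1},\quad t_j=(a_j-a_{j-1})r_j^2+a_{j-1}s_j^2 .$$
For $0\le j\le k+1$, define
$$\tilde\Gamma_j(w)=b_j|P_jw|^2+t_j-\Delta_j\sum_{0\le i<j}\frac{d_i^2}{b_i}-\mathbf 1_{1\le j\le k}\frac{(b_jr_j-a_{j-1}\Delta_jr_{j-1})^2}{\xi_j(\Delta_j)}.\tag{2.3}$$
Section 3 shows that these are covariances. Let $\Gamma_{k+1}=\tilde\Gamma_{k+1}$ and, for $j\le k$,
$$\Gamma_j(w)=\min_{c\in\mathbb R}\{\tilde\Gamma_j(w-cy_j/\Delta_j)+\lambda_jc^2\}.$$
Thus $\mathcal N(0,\Gamma_j)$ is $\mathcal N(0,\tilde\Gamma_j)$ reweighted by $\exp(-(X\cdot y_j/\Delta_j)^2/2\lambda_j)$. If $h=0$, then $\Gamma_0=\tilde\Gamma_0=0$.

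On $W=\{w\in\mathbb V:r_{k+1}=0\}$, define
$$K_{k+2}(w)=\Big(b_{k+1}+\frac1{\chi_k}\Big)|w|^2+\frac{r_k^2}{\chi_k^2}-\sum_{j=1}^{k+1}m_jt_j-2\sum_{j=0}^k\frac{\chi_jd_js_j}{\Delta_j},\qquad K_j=K_{j+1}-m_j\Gamma_j.$$

**Lemma 3.** The forms $K_1\le\dots\le K_{k+2}$ are positive definite on $W$.

*Proof.* Let $\Gamma_j^\circ$ be (2.3) without its last term. Use $m_jb_j=\chi_j^{-1}-\chi_{j-1}^{-1}$ for $j\le k$, $\sum_{j>i}m_j\Delta_j=\chi_i$, and $s_{k+1}=-r_k$. Collecting terms gives
$$K_{k+2}-\sum_{j=1}^{k+1}m_j\Gamma_j^\circ=2\lambda_kr_k^2+\frac{(w\cdot\mathbf n)^2}{\chi_0}-2\sum_{j=1}^km_jt_j+\sum_{j=0}^k\frac{(s_j-\kappa_jd_j)^2}{\chi_{j-1}\Delta_j}.$$
For $1\le j\le k$, minimizing over $c$ gives
$$\Gamma_j\le\Gamma_j^\circ-\frac{(s_j/\kappa_j+d_j)^2}{\kappa_j^{-1}+\chi_j^{-2}}.$$
Put $p_j=r_j/\chi_j$ and $z_j=\lambda_jr_j-\lambda_{j-1}r_{j-1}$. Then
$$s_j-\kappa_jd_j=\kappa_jz_j-m_j\Delta_j(p_j+p_{j-1}),\qquad s_j/\kappa_j+d_j=\theta_j(p_j-p_{j-1})/\kappa_j-z_j.$$
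Expanding the squares yields the identity
$$-2m_jt_j+\frac{(s_j-\kappa_jd_j)^2}{\chi_{j-1}\Delta_j}+m_j\frac{(s_j/\kappa_j+d_j)^2}{\kappa_j^{-1}+\chi_j^{-2}}=-2m_j(\lambda_jr_j^2-\lambda_{j-1}r_{j-1}^2)+\frac{2\kappa_j^2z_j^2}{\theta_j\Delta_j}.$$
Summing over $j$,
$$K_1(w)\ge\frac{(w\cdot\mathbf n)^2}{\chi_0}+2\sum_{j=0}^k(m_{j+1}-m_j)\lambda_jr_j^2 .$$
On $W$, the right side vanishes only at $w=0$. ∎

## 3. The Kac–Rice formula for trees

### Flags and their marks

If $h=0$, let $x_0=0$ and $V_0=\{0\}$, and let $\mathbb P^\circ$ be the law of $H$. If $h>0$, fix $x_0=\mu\mathbf n+y_0\in\mathbb S_0$ and $V_0=\operatorname{span}(\mathbf n,y_0)$. In that case $\mathbb P^\circ$ is the law of $H$ tilted by $e^{L_o}$, where $L_o=(\chi_0/\Delta_0)\,y_0\cdot\nabla H(x_0)$, and conditioned on $\nabla H(x_0)\in V_0$. Lemma 5 compares it with the true law.

A *flag* $v$ of depth $|v|=j\le k+1$ is an orthogonal sequence $(y_1,\dots,y_j)$ in $V_0^\perp$ with $|y_i|^2=\Delta_i$. Flags are ordered by extension. The empty flag is the root $o$, and $v^-$ is the parent of $v$. We write $m_v$ for $m_{|v|}$, and similarly for the other constants. Put
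$$y_v=y_j,\quad e_v=y_v/|y_v|,\quad x_v=x_0+y_1+\dots+y_j,\quad V_v=V_0\oplus\operatorname{span}(y_1,\dots,y_j),$$
$$H_v=H(x_v)-H(x_{v^-})-y_v\cdot\nabla H(x_{v^-}),\qquad g_v=\nabla H(x_v)-\nabla H(x_{v^-}),\qquad g_o=\nabla H(x_0).$$
A flag identifies $V_v$ with a subspace of $\mathbb V$.

Let $L_v=m_vH_v+(\chi_v/\Delta_v)\,y_v\cdot g_v$ and $\ell_v(x)=N^{-1}\operatorname{Cov}(L_v,H(x))$. With $t=x_v\cdot x$ and $t_-=x_{v^-}\cdot x$,
$$\begin{aligned}\ell_v(x)&=m_v[\xi(t)-\xi(t_-)-\xi'(t_-)(t-t_-)]+\frac{\chi_v}{\Delta_v}[\xi'(t)-\xi'(t_-)](t-t_-)\\&=\tfrac12\xi''(t_-)\theta_v(e_v\cdot x)^2+O(|e_v\cdot x|^3).\end{aligned}\tag{3.1}$$
For $1\le j\le k$, (2.2) gives
$$\ell_v(x_v)=E_j,\qquad\nabla\ell_v(x_v)=B_jx_v-B_{j-1}x_{v^-},\qquad\operatorname{Var}L_v=N(m_jE_j+\chi_jB_j).\tag{3.2}$$
For $j=k+1$, we have $L_v=H_v$, $\operatorname{Var}L_v=2NE_{k+1}$ and $\nabla\ell_v(x_v)=b_{k+1}x_v-a_k\chi_kx_{v^-}$.

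The *marks* of a flag of depth $j$ are
$$\begin{aligned}
\tau_v&=H_v-NE_j+(2m_j)^{-1}\log N&&(1\le j\le k),\\
X_v&=N^{-1/2}\big(P_{V_v}g_v-N\nabla\ell_v(x_v)\big),\qquad X_o=N^{-1/2}(g_o-NB_0x_0),\\
G_v(\chi_i)&=-\tfrac12\log|\det(1+a_j\chi_i^2-\chi_iA_v)|+Na_j\chi_i^2/4-c_{ji}&&(0\le j\le i\le k).
\end{aligned}$$
Here $A_v$ is the compression of $N^{-1}\nabla^2H(x_v)$ to $V_v^\perp$, and the constants $c_{ji}$ are chosen below. We put $G_v(0)=0$ and $\vartheta_v=X_v\cdot y_v/\Delta_v$.

A *$\delta$-state* is a flag $v$ of depth at most $k$ such that, for all $o<u\le v$,
$$\nabla H(x_u)\in V_u,\qquad|\tau_u|\le\delta N,\qquad|\vartheta_u|\le\delta\sqrt N .$$
Thus $y_u$ is a critical point of $H(x_{u^-}+\cdot)/N$ on a sphere in $V_{u^-}^\perp$. Its multiplier is $\beta_u=B_u+\vartheta_u/\sqrt N$ and its Hessian is $A_u-\beta_u$. The state is *regular* if $A_u\le B_u-c_0$ for all $o<u\le v$, where $c_0>0$ is fixed below. In the symmetric case we only count states with $y_1$ in a fixed open hemisphere.

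### Tree configurations

Let $T$ be a finite rooted tree of depth at most $k+1$. Let $I$ be its set of vertices of depths $1,\dots,k$, and call the vertices of depth $k+1$ *spins*. A *$T$-configuration* assigns a vector $y_v$ to each $v\neq o$ so that every path from the root is a flag. Let $V$ be the sum of all the $V_v$. Let $\rho=(e_u\cdot e_v)$, indexed by the $n_T$ incomparable pairs.

Let $F\ge0$ be a function of $H$ and the configuration, invariant under rotations fixing $V_0$. For a small constant $\delta_T>0$ and $\delta\le\delta_T$, define
$$\mathsf S_T^\delta(F)=\sum\int F\,\mathbf 1_{|\rho|\le\delta_T}\prod_{\text{spins }v}e^{H_v-NE_{k+1}}\,de_v .$$
The sum is over all $(y_v)_{v\in I}$ that make every $v\in I$ a $\delta$-state. Each $de_v$ is the uniform probability measure on the unit sphere of $V_{v^-}^\perp$.

For a fixed configuration, the Gaussian law $\mathbb P^T_{\rho,\tau}$ is obtained from $\mathbb P^\circ$ in two steps. First tilt by $e^L$, where $L=\sum_{v\ne o}L_v$. Then condition, for each $v\in I$, on $g_v\in V_v$ and on the value $\tau_v$.

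Next we define the limit. Let $\mathsf P(dG)$ be the centered Gaussian law with
$$\operatorname{Cov}(G_u(\chi),G_v(\chi'))=-\tfrac12\log(1-a_{u\wedge v}\chi\chi').$$
It has independent increments along the tree. Put $U_v=G_{v^-}(\chi_{v^-})+G_{v^-}(\chi_v)$. For constants $C_j>0$, let $\mathsf M_T$ be the product of the measure
$$\exp\Big(\sum_{v\neq o}U_v-2\sum_{v\in I}G_v(\chi_v)\Big)\mathsf P(dG)$$
with
$$\mathcal N(0,\tilde\Gamma_0)(dX_o)\prod_{v\ne o}C_v\,\mathcal N(0,\Gamma_v)(dX_v)\prod_{v\in I}e^{-m_v\tau_v}d\tau_v\prod_{\{u,v\}}\mathcal N(0,\varsigma_{uv})(d\mathsf r_{uv}).$$

**Proposition 4.** We have
$$\mathbb E^\circ\mathsf S_T^\delta(F)=\int_{|\rho|\le\delta_T,\ |\tau|_\infty\le\delta N}p_N(\rho,\tau)\,\mathbb E^T_{\rho,\tau}[D_NF]\,d\rho\,d\tau ,$$
where $p_N$ and $D_N$ have the following properties.

(a) $p_N\le CN^{n_T/2}\exp(-cN|\rho|^2-\sum_Im_v\tau_v)$. Also $0\le D_N\le D_N'\exp(-(1-C\delta)\sum_I\vartheta_v^2/2\lambda_v)$, where $D_N'$ is uniformly bounded in every $L^p(\mathbb P^T_{\rho,\tau})$, $p<\infty$.

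(b) If $T$ is a path, the $X_v$ are independent Gaussians under $\mathbb P^T_\tau$, with covariances $\tilde\Gamma_v$ and means $O((|\tau|+\log N)/\sqrt N)$.

(c) Let $\delta=\delta_N\to0$ with $\delta_N\ge N^{-1/4}$. Let $F$ be a bounded continuous function of $(\tau,X,G,\sqrt N\rho)$ with compact support in $\tau$. Then $\mathbb E^\circ\mathsf S_T^\delta(F)\to\mathsf M_T(F)$. The limit is unchanged if we restrict to events whose $\mathbb P^T_{\rho,\tau}$-probability tends to one for bounded $(\sqrt N\rho,\tau)$. Regularity of all $v\in I$ is such an event.

The constants $c_0$, $c_{ji}$ and $C_j$ do not depend on $T$.

*Proof.* **Step 1: covariances.** In this step $H$ is unconditioned and covariances are divided by $N$. For $x\in V$ and $z\in V^\perp$, the terms of $H(x+z)$ of different degrees in $z$ are independent. Also
$$\operatorname{Cov}(w\cdot\nabla H(x),w'\cdot\nabla H(x'))=\xi'(x\cdot x')\,w\cdot w'+\xi''(x\cdot x')(w\cdot x')(w'\cdot x).$$
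Hence the components of $(g_v)_{v\in I}$ along a unit vector of $V^\perp$ have a covariance matrix $\mathsf b(\rho)$ with diagonal $b_v$. Its off-diagonal entries are $0$ for comparable pairs and $a_{u\wedge v}\,y_u\cdot y_v+O(|\rho|^2)$ for incomparable pairs. These components are independent of $g_o$.

At $\rho=0$, the same formula shows that the variables $(H_v,P_Vg_v)$ split into the following independent blocks.

- The root block $P_{V_0}g_o$ has covariance $\tilde\Gamma_0$.
- Each incomparable pair has a block $(e_u\cdot g_v,\ e_v\cdot g_u)$, with variances $b_v,b_u$ and covariance $a_{u\wedge v}\sqrt{\Delta_u\Delta_v}$.
- Each $v$ of depth $j\ge1$ has a block consisting of $H_v$, $(e_v\cdot g_u)_{u<v}$ and $P_{V_v}g_v$.

In the last block, $H_v$ and the $e_v\cdot g_u$ are independent, with variances $\xi_j(\Delta_j)$ and $b_u$. For $w\in V_v$, the variable $w\cdot g_v$ has variance $b_j|w|^2+t_j$. Its covariance with $H_v$ is $b_jr_j-a_{j-1}\Delta_jr_{j-1}$, and its covariance with $e_v\cdot g_u$ is $\sqrt{\Delta_j}\,d_{|u|}$.

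Gaussian regression now gives (2.3) as the conditional covariance of $X_v$. For small $\rho$, the covariance of all the conditioned variables is bounded below, uniformly in $N$.

**Step 2: the tilt.** Tilting by $L_u$ adds $N\ell_u$ to $H$. By (3.1), this leaves $(H_v,g_v)$ unchanged when $v\ne u$ is comparable with $u$. This includes $u=o$ and $v=o$. The tilt by $L_o$ gives $g_o$ the mean $NB_0x_0$. Together with (3.2) and Step 1, this proves (b).

Let $u,v$ be incomparable and put $a=a_{u\wedge v}$. By (3.1), the tilt by $L_u$ shifts $H_v/N$ by $O(|\rho|^2)$ and shifts $g_v/N$ by $a\theta_u\sqrt{\Delta_v}\,\rho_{uv}e_u+O(|\rho|^2)$. Moreover
$$N^{-1}\operatorname{Cov}(L_u,L_v)=\tfrac12a\theta_u\theta_v\rho_{uv}^2+O(|\rho|^3).$$

**Step 3: the density.** The critical point equations are equivalent to $P_{V_v^\perp}g_v=0$ for $v\in I$. At a zero, their Jacobian is block triangular in the tree order, with diagonal blocks $N(A_v-\beta_v)$. We apply the weighted Kac–Rice formula [1, Chapter 6], change measure by $e^L$, and disintegrate over $\tau$.

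On the constraint set, $L_v=m_vH_v+N\chi_vB_v+\sqrt N\chi_v\vartheta_v$ for $v\in I$. We obtain the stated formula with
$$D_N=\prod_{v\in I}|\det(\beta_v-A_v)|\,e^{-N\phi_{a_v}(B_v)-\sqrt N\chi_v\vartheta_v}\,\mathbf 1_{|\vartheta_v|\le\delta\sqrt N}.$$
At $\rho=0$, a vertex $v\in I$ with $n=\dim V_v^\perp$ contributes to $p_N$ the factor
$$\frac{N^n\Delta_v^{n/2}\operatorname{Vol}(S^n)}{(2\pi Nb_v)^{n/2}\sqrt{2\pi N\xi_v(\Delta_v)}}\exp\Big(N\phi_{a_v}(B_v)+\tfrac12\operatorname{Var}L_v-m_vH_v-N\chi_vB_v\Big).$$
By Stirling's formula, (2.2) and (3.2), this is asymptotic to $c_vN^{-1/2}e^{-m_v(H_v-NE_v)}=c_ve^{-m_v\tau_v}$, where $c_v>0$ depends only on $|v|$. A spin contributes $1$.

By adding the vectors $e_v$ one at a time, one sees that $\rho$ has density $(N/2\pi)^{n_T/2}\det(1+\rho)^{N/2}$, up to a factor converging to a continuous function equal to $1$ at $0$. Here $1+\rho$ denotes the Gram matrix. Therefore, with $z_v=H_v/N-E_v$,
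$$p_N=(1+o(1))\,J(\rho)\,(N/2\pi)^{n_T/2}e^{N\Phi(\rho,z)}\prod_{v\in I}c_ve^{-m_v\tau_v}.$$
The function $J$ is continuous, and the pair blocks give $J(0)=\prod(1-a_{u\wedge v}^2\kappa_u\kappa_v)^{-1/2}$. In the symmetric case, averaging over the hemisphere modifies $J$ continuously and halves $c_1$. The exponent is the smooth function
$$\Phi=\tfrac12\log\det(1+\rho)-\tfrac12\log\frac{\det\mathsf b(\rho)}{\det\mathsf b(0)}+\frac1N\sum_{\{u,v\}}\operatorname{Cov}(L_u,L_v)-\tfrac12\mathsf d^{\top}\mathsf C(\rho)^{-1}\mathsf d .$$
Here $N\mathsf C(\rho)$ is the covariance of the conditioned variables among $(H_v,P_Vg_v)$, and $N\mathsf d$ lists their prescribed values minus their tilted means.

By Steps 1 and 2, $\Phi$ has no constant or linear term, and its quadratic part is diagonal. The coefficient of $-z_v^2/2$ is $1/\xi_v(\Delta_v)$. The coefficient of $-\rho_{uv}^2/2$ is
$$1-a^2\kappa_u\kappa_v-a\theta_u\theta_v+\frac{a^2(\theta_u^2\kappa_v+\theta_v^2\kappa_u-2a\theta_u\theta_v\kappa_u\kappa_v)}{1-a^2\kappa_u\kappa_v}=\frac1{\varsigma_{uv}}.$$
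This includes spins, for which $\kappa=0$. The bound on $p_N$ follows. In the variable $\sqrt N\rho_{uv}$, each pair contributes $\Pi_{uv}^{-1/2}\mathcal N(0,\varsigma_{uv})$ in the limit.

**Step 4: the determinants.** Let $|u|\le k$. The compressions $M_u$ of $A_u$ to $V^\perp$ are GOE matrices with entry covariances $\xi''(x_u\cdot x_{u'})/N$. They are unaffected by the conditioning and the tilt, and are independent of $X$. The difference $A_u-M_u$ has bounded rank, and its norm has bounded exponential moments of every order.

Majorize $x\mapsto\log|\beta_u-x|$ by a smooth Lipschitz function $g$ that agrees with it near the support of the semicircle law. Then $|\operatorname{tr}g(A_u)-\operatorname{tr}g(M_u)|\le C(1+\|A_u-M_u\|)$. By (F5), $|\det(\beta_u-A_u)|e^{-N\phi_{a_u}(\beta_u)}$ is bounded in every $L^p$ on the event $|\vartheta_u|\le\delta\sqrt N$. A Taylor expansion of $\phi_{a_u}$ at $B_u$ completes (a).

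Now let $(\sqrt N\rho,\tau)$ be bounded. In the asymptotically orthonormal basis $(e_v)_{v\not\le u}$ of $V\ominus V_u$, (3.1) shows that the corresponding block of $A_u$ converges to $\operatorname{diag}(a_{u\wedge v}\theta_v)$. The block between $V\ominus V_u$ and $V^\perp$ is independent of $M_u$. By regression on the $P_{V^\perp}g_v$, the Gram matrix of its rows converges to $\operatorname{diag}(a_u-a_{u\wedge v}^2\kappa_v)$.

So the Schur complement of the $V^\perp$ block in $1+a_u\chi^2-\chi A_u$ converges to the diagonal matrix with entries
$$(1-a_{u\wedge v}\chi\chi_{v^-})(1-a_{u\wedge v}\chi\chi_v),\qquad v\not\le u.\tag{3.3}$$
These entries are positive for $\chi$ up to a constant larger than $\chi_u$ that does not depend on $T$. This proves regularity, for a suitable $c_0$. Expanding the log determinant in $\beta_v$ then gives, in probability,
$$D_N=(1+o(1))\prod_{v\in I}c'_v\exp\big(-2G_v(\chi_v)-\vartheta_v^2/2\lambda_v\big),\tag{3.4}$$
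where $c'_v$ depends only on $|v|$.

**Step 5: identification.** By (3.3), $G_u(\chi)$ differs from the same statistic of $M_u$ by $\sum_{v\not\le u}\operatorname{Cov}_{\mathsf P}(G_u(\chi),U_v)+o(1)$. The corresponding sum over $o<v\le u$ depends only on $|u|$ and $\chi$. By (F5), we can therefore choose the $c_{ji}$ so that the limiting law of $G$ under $\mathbb P^T_{\rho,\tau}$ is $\mathsf P$ tilted by $\exp\sum_vU_v$, for every $T$.

The normalizing constant of this tilt is $\exp(\frac12\operatorname{Var}\sum_vU_v)$. An incomparable pair contributes $\Pi_{uv}^{-1/2}$ to it, which is exactly the factor found in Step 3. The other terms give one constant per vertex, depending only on its depth.

Finally, the factors $e^{-\vartheta_v^2/2\lambda_v}$ turn $\tilde\Gamma_v$ into $\Gamma_v$. Part (a) supplies domination and uniform integrability, and (c) follows. ∎

**Lemma 5.** Let $h>0$. Rotate $H$ by a uniform rotation that fixes $\mathbf n$ and takes its maximizer on $\mathbb S_0$ to $x_0$. The resulting law is within $o(1)$ in total variation of
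$$\mathrm{const}\cdot\exp\big(-2G_o(\chi_0)-\vartheta_o^2/2\lambda_0\big)\,\mathbb P^\circ .$$
In particular, it and $\mathbb P^\circ$ are mutually contiguous.

*Proof.* Apply the Kac–Rice formula to the critical points on $\mathbb S_0$ whose multiplier is within $\delta_N$ of $B_0$, where $\delta_N\to0$ slowly. By (F4), the intensity measure of the fields seen from these points is within $o(1)$ of the law in question. As in Step 3, it equals a deterministic multiple of $D_N\mathbb P^\circ$, where $D_N$ is formed with the single vertex $o$. Step 4 gives (3.4) for this vertex, and the uniform integrability of both sides. ∎

## 4. Level fields

Call a point *$\delta$-high* for a level-$j$ field $F$ if $F\ge N(E_j-\delta)$ there.

**Lemma 6.** Let $F$ be a level-$j$ field. For each $\varepsilon>0$ there is $\delta>0$ such that (a)–(c) hold overwhelmingly.

(a) If $j\le k$, every $\delta$-high point is within $\varepsilon$ of one of at most $e^{\varepsilon N}$ critical points. At these points, $F/N$ is within $\varepsilon$ of $E_j$ and the multiplier is within $\varepsilon$ of $B_j$.

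(b) If $j\le k$, the normalized overlap of two $\delta$-high points is within $\varepsilon$ of $\{0,1\}$, or of $\{0,\pm1\}$ if $\xi_j$ is even.

(c) If $j=k+1$, then for every unit vector $e'$,
$$\int_{|e\cdot e'|>\varepsilon}\exp\big(F(\sqrt{\Delta_{k+1}}\,e)-NE_{k+1}\big)\,de\le e^{-\delta N}.$$

Moreover, for $j\le k$, each sufficiently small fixed $t>0$, and large $N$,
$$\mathbb P\big(\max F\ge N(E_j+t)\big)\le e^{-m_jtN/2}.\tag{4.1}$$

*Proof.* Write $\zeta=\xi_j$, drop the index $j$ from $m,\Delta,b,E,B$, and let $\psi(s)=\chi_{j-1}-ms$. First let $j\le k$.

Apply (F2) with this $\psi$ to $y\mapsto F(\alpha y)$. The bound is smooth in $\alpha$. At $\alpha=1$, integration by parts shows that it has value $E$ and derivative $\Delta B$. Take $\alpha$ slightly above and slightly below $1$ and use (F1). We find that, for small $\delta$, overwhelmingly $|y\cdot\nabla F(y)/(N\Delta)-B|\le\varepsilon$ at every $\delta$-high point. Also, overwhelmingly $\max F\le N(E+\delta)$.

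The single-edge case of Proposition 4(a) applies to $F$, since its proof uses only (2.2) and $\lambda_j>0$. Thus critical points with value near $NE$ and multiplier near $B$ have intensity at most $Ce^{-m\tau}d\tau$. This gives (4.1) and the count in (a).

Now work under the single-edge law at a point $y$, with $|\tau|\le2\delta N$. Consider the slice of points whose normalized overlap with $y$ is $t\in(-1,1)$. On it, $F$ is the sum of $F(ty)$ and a centered field with mixture
$$s\mapsto\zeta(t^2\Delta+s)-\zeta(t^2\Delta)-s\,\zeta'(t\Delta)^2/b$$
on a sphere of squared radius $(1-t^2)\Delta$. The variable $F(ty)/N$ concentrates at $m\zeta(t\Delta)+\chi_jt\zeta'(t\Delta)+O(\delta)$.

Put $r=|t|\Delta$ and use (F2) with the test function $s\mapsto\psi(\max(t^2\Delta+s,r))$. Up to $O(\delta)+o(1)$, the expected maximum of $F/N-E$ on the slice is at most
$$m\zeta(t\Delta)+\chi_jt\zeta'(t\Delta)-\frac{\psi(r)\zeta'(t\Delta)^2}{2b}+\frac{r-t^2\Delta}{2\psi(r)}-\frac m2\zeta(r)+\frac1{2m}\log\frac{\psi(r)}{\chi_{j-1}}.$$
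The second and third terms sum to at most $\chi_j^2t^2b/(2\psi(r))$. Adding the fourth term to this gives $r/(2\chi_{j-1})$. The whole expression is thus at most
$$\Upsilon(t)=m[\zeta(t\Delta)-\zeta(r)]+\tfrac m2f_j(r).$$
By (2.1), $\Upsilon<0$ on $[-1,1]$ except at $0$ and $1$, and at $-1$ if $\zeta$ is even.

Take a finite net in $t$, and use (F1) and concentration. Except with probability $e^{-cN}$, where $c$ does not depend on small $\delta$, every $\delta$-high point has overlap with $y$ near one of these exceptional values. By the intensity bound and Cauchy–Schwarz, for $\delta\ll c$ this holds overwhelmingly for all $\delta$-high critical points $y$ at once.

Each connected component of the set of $\delta$-high points contains such a $y$. By connectedness, the component lies in a small neighborhood of $y$. This proves (a) and (b).

For (c), tilt by $e^{F(y)}$ without conditioning. The slice now has mean $N\zeta(t\Delta)$ and mixture $\zeta(t^2\Delta+s)-\zeta(t^2\Delta)$. The second bound of (F2), with the same test function, bounds its free energy, including its volume, by $E_{k+1}+\Upsilon(t)$. Here $m=1$, and $\Upsilon$ is bounded away from zero outside any neighborhood of $0$. Small caps around $t=\pm1$ are negligible by their volume.

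Let $\mathsf m$ be the measure in (c). Call $e$ *typical* if $\mathsf m\{e'':|e\cdot e''|>\varepsilon^2/2\}\le e^{-cN}$. For small $c$, we have just shown that the expected mass of atypical points is exponentially small. Restrict $\mathsf m$ to the typical points of a cap $\{e\cdot e'>\varepsilon\}$. Its barycenter has norm at least $\varepsilon$, so a fraction at least $\varepsilon^2/2$ of pairs have overlap above $\varepsilon^2/2$. Its mass is therefore at most $2\varepsilon^{-2}e^{-cN}$. ∎

**Lemma 7.** Let $F_1,F_2$ be level fields of levels at most $k$ in the same space. Suppose that $F_2(y)=F_2'(y)+\frac N2\,y\cdot My$, where $M$ is a GOE matrix of variance $a_*/N$, $a_*>0$, independent of $(F_1,F_2')$. For each $\varepsilon>0$ there is $\delta>0$ such that, overwhelmingly, every $\delta$-high point of $F_1$ has normalized overlap in $[-\varepsilon,\varepsilon]$ with every $\delta$-high point of $F_2$. The constants depend only on $\varepsilon$, $a_*$ and the model.

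*Proof.* Let $E,m$ be the constants of $F_2$. For a unit vector $e$, let
$$Y(e)=\max\{F_2(y):|y\cdot e|\ge\varepsilon|y|/2\},\qquad \bar Y(e)=\mathbb E[Y(e)\mid F_1,F_2'].$$
Adding $\eta ee^\top$ to $M$ raises $Y(e)$ by at least $4c_1\eta N$, where $c_1=c_1(\varepsilon)>0$. This shift has squared Cameron–Martin norm at most $C\eta^2N$.

Suppose that $\bar Y(e)\ge N(E-c_1\eta)$ for some $e$. By concentration and the Cameron–Martin formula, the conditional probability that $\max F_2\ge N(E+2c_1\eta)$ is then at least $\frac14e^{-C\eta^2N}$. By (4.1), our supposition has probability at most $4e^{(C\eta^2-mc_1\eta)N}$. Fix $\eta$ so small that this decays exponentially.

On the complementary event, each $e$ satisfies $Y(e)<N(E-c_1\eta/2)$ except with conditional probability $e^{-c\eta^2N}$. Apply Lemma 6(a) to $F_1$ with a tolerance much smaller than $\varepsilon$ and $c\eta^2$, and take a union bound over the resulting critical points. ∎

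## 5. The geometry of states

Proposition 4(a) and Cauchy–Schwarz give the following **counting principle**. Let $\delta_N\to0$, and suppose that a property is $\mathbb P^T_{\rho,\tau}$-overwhelming, uniformly for $|\rho|\le\delta_N$ and $|\tau|_\infty\le\delta_NN$. Then the configurations in this range that violate it make an exponentially small expected contribution to $\mathsf S_T^{\delta_N}$. If $T$ has no spins, w.h.p. there are no such configurations. Also, the number of $\delta_N$-states is w.h.p. at most $e^{o(N)}$.

For a state $u$, let $F_u(y)=H(x_u+y)-H(x_u)$, $y\in V_u^\perp$. Under the law attached to the path to $u$, this is exactly a level-$(|u|+1)$ field. Call a flag $v$ of depth at most $k$ *$\delta$-high* if $H(x_u)-H(x_0)\ge N(\bar E_u-E_0-\delta)$ for all $u\le v$.

**Proposition 8.** For each $\delta_N\to0$ there is $\delta_N'\to0$ such that the following hold w.h.p. under $\mathbb P^\circ$.

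(a) Every $\delta_N$-high flag is within $\delta_N'$ of a $\delta'_N$-state, up to sign in the symmetric case.

(b) All $\delta_N$-states are regular, and incomparable ones satisfy $|e_u\cdot e_v|\le\delta_N'$.

(c) For fixed $n$, every $\delta_N$-state of depth less than $k$ has at least $n$ children that are $\delta_N'$-states.

(d) For every $\delta_N$-state $u$ of depth $k$, the field $F_u$ has free energy within $\delta_N'$ of $E_{k+1}$ and, for each fixed $\varepsilon$, satisfies Lemma 6(c).

*Proof.* Apply the counting principle to paths. W.h.p., all the fields $F_u$ satisfy Lemma 6, (F3) and concentration of the free energy, at any fixed tolerance. They therefore do so at some tolerance tending to zero. This gives (c) and (d). All states are regular, because $A_u$ is a GOE matrix under the law of the path to $u$, and $2\sqrt{a_u}<B_u-c_0$.

For (a), use induction on the depth. Round the parent flag to a state $u$. Project the last increment onto $V_u^\perp$ and normalize it. By (F1), the result is $o(1)$-high for $F_u$, and Lemma 6(a) rounds it to a child of $u$.

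By (F1), a regular critical point has no other critical point within some fixed distance. Hence Lemma 6(b) gives (b) for siblings. Here $\xi_j$ can be even only when $j=1$ in the symmetric case, and then the hemisphere convention excludes antipodes.

For other pairs, use induction on $|u|+|v|$. Suppose that $|v|\ge|u|$, so that $v^-\ne u\wedge v$. Let $T$ be the union of the paths to $u^-$ and $v^-$. By induction, this configuration has $\rho=o(1)$, and $e_u,e_v$ are within $o(1)$ of $V^\perp$.

Under $\mathbb P^T_{\rho,\tau}$, the restrictions of $F_{u^-}$ and $F_{v^-}$ to $V^\perp$ are level fields. Their quadratic parts have variance parameters $a_{u^-}$ and $a_{v^-}$, and covariance parameter $a_{u\wedge v}+o(1)$. So the second has an independent GOE component with parameter at least $a_{v^-}-a_{u\wedge v}-o(1)$, which is bounded away from zero. Lemma 7 and the counting principle give $e_u\cdot e_v=o(1)$. ∎

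The method of moments requires these facts under every $\mathbb P^T_{\rho,\tau}$. We first put them in a form that is stable under perturbation. Let $\Omega(\varepsilon,\delta,C)$ be the event on which the following hold.

1. For any two $\delta$-high flags $(y_j)$ and $(y_j')$, there is $i\ge0$ such that $|y_j-y_j'|\le\varepsilon$ for $j\le i$ and $|e_j\cdot e'_{j'}|\le\varepsilon$ for $j,j'>i$. In the symmetric case, one flag may first be replaced by its negative.
2. For every $\delta$-high flag $u$ of depth $k$, the field $F_u$ satisfies the inequality of Lemma 6(c).
3. $\|H\|_{C^3}\le CN$.

A perturbation of $C^3$ norm $o(N)$ takes $\Omega(\varepsilon,\delta,C)$ into $\Omega(\varepsilon,\delta/2,2C)$.

**Lemma 9.** There are $C$, $\varepsilon_N\to0$ and $\eta_N\ge N^{-1/4}$ such that $\Omega_N=\Omega(\varepsilon_N,\eta_N,C)$ satisfies $\mathbb P^T_{\rho,\tau}(\Omega_N)\to1$ for every $T$, uniformly for bounded $(\sqrt N\rho,\tau)$. In particular, $\mathbb P^\circ(\Omega_N)\to1$.

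*Proof.* Fix $\varepsilon$. By Proposition 8 and (F1), $\Omega(\varepsilon,\delta_N,C)$ holds w.h.p. for every $\delta_N\to0$. Hence, for some fixed $\delta$, the event $\Omega=\Omega(\varepsilon,\delta,C)$ has $\mathbb P^\circ$-probability at least $1/2$ for large $N$.

Fix $T$ and let $\delta_N\to0$ slowly. By Proposition 8(b)–(d), w.h.p. $\mathsf S_T^{\delta_N}(\mathbf 1_{|\rho|\le\delta_N})\ge e^{-o(N)}$. Take the expectation on $\Omega$ and apply Proposition 4(a). We find some $\rho=o(1)$ and $\tau=o(N)$ such that $\mathbb P^T_{\rho,\tau}(\Omega)\ge e^{-o(N)}$. By Gaussian isoperimetry and (F1), under this law $H$ is w.h.p. within $C^3$ distance $o(N)$ of $\Omega$.

Now take any other $\rho'=o(1)$ and $\tau'=o(N)$. Realize the two configurations within $o(1)$ of each other. Each law is that of $\mathfrak m+(1-\mathsf Q)\tilde H$. Here $\tilde H$ is the centered unconditioned field, $\mathfrak m$ is deterministic, and $\mathsf Q$ is the projection of rank $O(N)$ in Cameron–Martin space onto the conditioned variables.

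These variables depend on the configuration in a uniformly Lipschitz way, and their covariance is bounded below. So the two projections differ by $o(1)$ in operator norm, and the two means differ by $o(\sqrt N)$ in Cameron–Martin norm. If we use the same $\tilde H$, the two fields differ w.h.p. by $o(N)$ in $C^3$.

Thus $\mathbb P^T_{\rho',\tau'}(\Omega(\varepsilon,\delta/2,2C))\to1$. Since $\delta$ does not depend on $T$, a diagonal argument over $\varepsilon$ and $T$ finishes the proof. ∎

## 6. High flags carry the Gibbs measure

In this section $H$ has its original law. The first lemma is a form of Subag's uniform concentration [20].

**Lemma 10.** Let $\eta>0$, let $n$ be large enough, and write $\bar\sigma=n^{-1}\sum_{l\le n}\sigma^l$. W.h.p., for all $0\le j\le k$,
$$\int\mathbf 1\{|R_{ll'}-q_j|\le\tfrac1n\ \ \forall l\ne l'\}\exp\Big(\sum_{l\le n}[H(\sigma^l)-H(\bar\sigma)]\Big)d\sigma^1\cdots d\sigma^n\le e^{nN(P-\bar E_j+\eta)}.$$

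*Proof.* Take an $n^{-1/2}$-net of $\{|x|^2=q_j\}$ of size at most $(Cn)^N$. Each $\bar\sigma$ is within $Cn^{-1/2}$ of a net point $x$. Then $\sigma^l\cdot x=q_j+O(n^{-1/2})$ for all $l$. Replace the exponent by $\sum_lH_x(\sigma^l)$, where
$$H_x(\sigma)=H(\sigma)-H(x)-\nabla H(x)\cdot(\sigma-x).$$
By (F1), the error is $O(Nn^{1/2})$.

The covariance of $H_x(\sigma)$ and $H_x(\sigma')$ vanishes when $\sigma\cdot x=\sigma'\cdot x=\sigma\cdot\sigma'=q_j$. So the new exponent has variance $O(Nn^{3/2})$. W.h.p., simultaneously over the net, the logarithm of the integral attached to $x$ exceeds its mean by at most $CNn^{3/4}\sqrt{\log n}$.

That mean is at most $n\,\mathbb E\log\int e^{H_x}$, with the integral taken over the slab $\sigma\cdot x=q_j+O(n^{-1/2})$. Apply (F1), and (F2) with mixture $\xi_{j+1}$ and $\psi=\chi(q_j+\cdot)$. This bounds the mean by $nN(P-\bar E_j+O(n^{-1/2})+o(1))$. ∎

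Call $\sigma$ *$\delta$-covered* if there are $x_0',\dots,x_k'$ in the unit ball such that, for all $i,j$,
$$|x_i'\cdot x_j'-q_{i\wedge j}|\le\delta,\quad|x_j'\cdot\sigma-q_j|\le\delta,\quad|x_j'\cdot\mathbf n-\mu|\le\delta,\quad H(x_j')\ge N(\bar E_j-\delta).$$

**Proposition 11.** For each $\delta>0$, the Gibbs mass of the $\delta$-covered points tends to $1$ in probability.

*Proof.* Suppose not. The free energy at field $h'$ is at most $P+(h'^2-h^2)\chi_0/2$, so $\sigma\cdot\mathbf n$ concentrates at $\mu$ under the Gibbs measure.

Fix $s\ll\delta$ and write $H=H^\flat+s\tilde H$, where $\tilde H$ is centered, has mixture $\xi$, and is independent of $H^\flat$. Let $\mathcal B$ be the set of $\sigma$ with $|\sigma\cdot\mathbf n-\mu|\le\delta/2$ that are not $\delta/2$-covered for $H^\flat$. This set depends only on $H^\flat$. By (F1), along a subsequence, $\log\int_{\mathcal B}e^H\ge NP-o(N)$ with probability bounded below.

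Let $(\mathsf p_\alpha)$ be the Ruelle cascade. Let $z_\alpha\in\mathbb R^N$ and $\mathsf y_\alpha\in\mathbb R$ be independent centered Gaussian processes with covariances $N\xi'(q)\,\mathrm{Id}$ and $N(q\xi'(q)-\xi(q))$, where $q=q_{|\alpha\wedge\alpha'|}$. Let $\mathbb E'$ denote expectation given $H^\flat$. For $1-s^2\le t\le1$, define
$$\varphi_{\mathcal B}(t)=\frac1N\mathbb E'\log\sum_\alpha\mathsf p_\alpha\int_{\mathcal B}e^{H^\flat(\sigma)+\sqrt{t-1+s^2}\,\tilde H(\sigma)+\sqrt{1-t}\,z_\alpha\cdot\sigma+\sqrt t\,\mathsf y_\alpha}d\sigma+(1-t)E_{k+1}.$$
We add to the exponent the independent perturbation of Talagrand's positivity principle [16]. It has supremum norm $o(N)$, and it makes $\mathbb E'\langle\mathbf 1\{R_{12}\le-\varepsilon\}\rangle\to0$ for every $\varepsilon>0$, uniformly over the measure being perturbed. Gaussian integration by parts gives
$$\varphi_{\mathcal B}'(t)=-\tfrac12\mathbb E'\big\langle\xi(R_{12})-\xi(q)-\xi'(q)(R_{12}-q)\big\rangle_t,\qquad q=q_{|\alpha^1\wedge\alpha^2|}.\tag{6.1}$$

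At $t=1$, the cascade contributes $Y=\frac12(q_k/\chi_k-\bar E_k)$, by (2.2). By concentration in $\tilde H$, we have $\varphi_{\mathcal B}(1)\ge P+Y-o(1)$ with probability bounded below.

On the other hand, $\varphi_{\mathcal B}(1-s^2)\le\varphi_{\mathbb S}(1-s^2)$. The right side concentrates at its mean, which is Guerra's interpolation [7] at time $1-s^2$. Up to $o(1)$, this is at most its value at time $0$. Talagrand's bound [23] for that value, with Lagrange multiplier $1/\chi_k$, is
$$\tfrac12(\bar E_k+\chi_k^{-1}-1+\log\chi_k)+E_{k+1}=P+Y.$$

We can therefore fix realizations of $H^\flat$ with three properties:

- $\varphi_{\mathcal B}(1)\ge\varphi_{\mathcal B}(1-s^2)-o(1)$;
- $\log\int_{\mathcal B}e^{H^\flat}\ge N(P-Cs)$;
- $H^\flat$ satisfies the bound of Lemma 10 with $\eta=\delta/8+Cs$, for a fixed $n\gg1/\delta$.

By (6.1), positivity, and the strict convexity of $\xi$ on $[0,1]$, there are times $t_N$ at which $R_{12}-q_{|\alpha^1\wedge\alpha^2|}\to0$ in probability.

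By the invariance of Ruelle cascades [17, Theorem 4.4], the tree spanned by the sampled $\alpha$'s has its original law. So the following pattern has positive probability, independent of $N$. There is a replica $\sigma^0$ and, for each $j\le k$, a group of $n$ replicas whose paths meet that of $\sigma^0$, and each other, exactly at depth $j$.

Let $x_j'$ be the barycenter of group $j$. On this pattern, these points satisfy w.h.p. all the inner product conditions for $\sigma^0$ to be $\delta/2$-covered. Since $\sigma^0\in\mathcal B$, some $j$ must have $H^\flat(x_j')<N(\bar E_j-\delta/2)$.

We now bound the probability of this. After absorbing $e^{\sqrt t\,\mathsf y_\alpha}$ into the cascade weights and normalizing, the weights are independent of $z$. Markov's and Jensen's inequalities then show that the average of $e^{\sqrt{1-t}\,z_\alpha\cdot\sigma}$ over $\alpha$ lies w.h.p. in $[e^{-CsN},e^{CsN}]$, uniformly in $\sigma$. So the Gibbs density of $\sigma$ is w.h.p. at most $\exp(H^\flat(\sigma)-NP+CsN)$.

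By Lemma 10, a group with the correct overlaps and such a low barycenter has Gibbs probability at most $\exp(nN(Cs-3\delta/8))$. This tends to zero, which is a contradiction. ∎

## 7. Proof of Theorems 1 and 2

We work under $\mathbb P^\circ$ and apply Lemma 5 at the end. Let
$$\mathcal Z_N=e^{H(x_0)+N(P-E_0)}\,N^{-\sum_{j=1}^k1/(2m_j)}.$$

**Step 1: cells.** By Proposition 11, (F4) and Gram–Schmidt orthogonalization, all but $o(1)$ of the Gibbs mass lies at points $\sigma$ with $|P_{V_u}\sigma-x_u|=o(1)$ for some $o(1)$-high flag $u$ of depth $k$. By Proposition 8(a), there is therefore $\delta_N\to0$, with $\delta_N\ge N^{-1/4}$, such that the cells
$$\mathcal C_u=\{\sigma:|P_{V_u}\sigma-x_u|\le\delta_N\}$$
of the $\delta_N$-states of depth $k$ carry mass $1-o(1)$. In the symmetric case we must add their mirror images. This doubles $Z_N$ and produces the signs $\epsilon_l$.

Parametrize $\mathcal C_u$ by a spin $v$ with parent $u$ and a vector $w\in W$:
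$$\sigma=x+\sqrt{1-|x|^2}\,e_v,\qquad x=x_u+N^{-1/2}P_kw.$$
Then $\sigma=x_v+N^{-1/2}w+O(|w|^2/N)$.

If $\sigma$ also lies in the cell of another state $u'$, or in its mirror image, then Proposition 8(b) forces $|e_v\cdot e_{u'}|\ge c$. There are only $e^{o(N)}$ states. By Proposition 8(d), the total weight counted more than once is at most $e^{-cN}\mathcal Z_N$. We may thus add up the cells as if they were disjoint.

**Step 2: expansion in a cell.** The volume element is a constant times $(1+o(1))(1-|x|^2)^{N/2}de_v\,dw$. By (3.2),
$$P_{V_v}\nabla H(x_v)=N(b_{k+1}x_v+x_u/\chi_k)+\sqrt N\,\bar X_v,\qquad \bar X_v=\sum_{u'\le v}X_{u'}.$$
The term of order $N$ cancels the first derivative of the volume element.

By the counting principle, outside a set of negligible total weight, the gradient and Hessian of $H/N$ on $V_v$ at $x_v$ are within $o(1)$ of those of $x\mapsto h\mathbf n\cdot x+\sum_{u'\le v}\ell_{u'}(x)$. Differentiate (3.1) twice along $w$ and sum over $u'$, including the root. The terms containing $\xi'''$ telescope to zero, leaving
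$$\sum_{j=1}^{k+1}m_jt_j+2\sum_{j=0}^k\chi_jd_js_j/\Delta_j.$$
The curvature of the parametrization contributes $-b_{k+1}|w|^2$. The volume element contributes $-|w|^2/\chi_k-r_k^2/\chi_k^2$. With (F1), we obtain
$$\frac{e^{H(\sigma)}d\sigma}{\mathcal Z_N}=c\exp\Big(\sum_{o<u'\le u}\tau_{u'}+\bar X_v\cdot w-\tfrac12K_{k+2}(w)+o(1)(1+|w|^2)\Big)e^{H_v-NE_{k+1}}de_v\,dw.\tag{7.1}$$

**Step 3: tails.** Along a path, index the marks by depth and regard $\bar X_j$ as a linear form on $W$. Put $Q_j=\frac12K_{j+1}^{-1}(\bar X_j)$. By Lemma 3, for $1\le j\le k+1$,
$$\int e^{m_j(Q_j-Q_{j-1})}\,\mathcal N(0,\Gamma_j)(dX_j)\ \text{ is a finite constant that does not depend on }\bar X_{j-1}.\tag{7.2}$$
Let $\Lambda_j=\exp\sum_{i=1}^jm_i(Q_i-Q_{i-1})$. Finiteness of the Gaussian integral of the exponential of a quadratic form is an open condition on the form. So (7.2), Proposition 4(a), (b) and Hölder's inequality give, for some $\eta>0$ and all $|\tau|_\infty\le\delta_NN$,
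$$\mathbb E^T_\tau\big[D_N\Lambda_je^{\eta|X|^2}\big]\le Ce^{o(1)|\tau|},\tag{7.3}$$
where $T$ is the path of length $j$. The factor on the right accounts for the means of the $X_i$, whose squares are $o(1)(1+|\tau|)$.

For $1\le j\le k$, let $Y_j=\tau_1+\dots+\tau_j+Q_j-Q_0$. Summation by parts gives
$$\exp\Big(-\sum_{i\le j}m_i\tau_i\Big)=\Lambda_j\exp\Big(\sum_{i<j}(m_{i+1}-m_i)Y_i-m_jY_j\Big).$$
Also $\sum_{i\le j}|Y_i|\ge\frac12\sum_{i\le j}|\tau_i|-C|X|^2$.

Suppose that $Y_i\le M_i$ for $i<j$ and $Y_j>M_j>0$. Since $m_{i+1}>m_i$, for every small $\gamma>0$ the last exponential is at most
$$C(M_1,\dots,M_{j-1})\,e^{-m_jM_j/2}\,e^{-\gamma|\tau|+C\gamma|X|^2}.$$
By (7.3), the expected number of such states is at most $C(M_1,\dots,M_{j-1})e^{-m_jM_j/2}$. Choose $M_1\ll\dots\ll M_k$ in turn. Then, with probability as close to $1$ as we wish, all states satisfy $Y_j\le M_j$ for all $j$.

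The integral over $w$ of the first exponential in (7.1) is at most $Ce^{Q_0}\exp(Y_k+Q_{k+1}-Q_k+o(1)|X|^2)$. The factor $e^{Q_0}$ is tight. Multiplying the rest by $e^{-\sum m_i\tau_i}$ gives
$$\Lambda_{k+1}\exp\Big(\sum_{i=1}^k(m_{i+1}-m_i)Y_i+o(1)|X|^2\Big).$$
When all $Y_i\le M_i$, this is at most $C\Lambda_{k+1}e^{-\gamma|\tau|+C\gamma|X|^2}$.

By (7.3), the weight (7.1) of paths with $|\tau|+|X|>M$ therefore tends to zero in probability as $N\to\infty$ and then $M\to\infty$. For bounded $(\tau,X)$, large values of $G$ are negligible by Proposition 4(c), and large values of $w$ are negligible because $K_{k+2}>0$.

**Step 4: moments.** Define a marked Poisson cascade as follows. The root has independent marks $G_o\sim\mathsf P$ and $X_o\sim\mathcal N(0,\tilde\Gamma_0)$. The children $v$ of a vertex of depth $j-1<k$ form a Poisson process with intensity
$$C_j\,e^{-m_j\tau}d\tau\ \mathcal N(0,\Gamma_j)(dX)\ e^{U_v-2G_v(\chi_j)}\,\mathsf P(dG_v\mid G_{v^-}).$$
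A vertex $u$ of depth $k$ carries the measure of spins $C_{k+1}e^{G_u(\chi_k)}\mathcal N(0,\Gamma_{k+1})(dX)$. Attach independent variables $\mathsf r_{uv}$ to incomparable pairs. By the Mecke formula, $\mathsf M_T$ is the intensity of embeddings of $T$ in this cascade.

In (7.1), insert a continuous compactly supported cutoff in $(\tau,X,G,w)$, drop the $o(1)$, and keep only regular states. Let $\hat Z_N$ be the total mass. Let $\hat Y_N$ be the $n$-replica integral of a bounded continuous nonnegative function of the tree shape, the root marks, the vectors $w^l$ and $\sqrt N\rho$. We allow $n=0$. Define $\hat Z$ and $\hat Y$ from the cascade in the same way, averaging over the $\mathsf r_{uv}$.

Expand $\hat Y_N\hat Z_N^p$ according to the tree $T$ formed by its $n+p$ paths, and work on the event $\Omega_N$ of Lemma 9. States with bounded $\tau$ are $\eta_N$-high, and distinct regular siblings are separated. So incomparable states have $|\rho_{uv}|\le\varepsilon_N$.

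Consider the part of the integral where a spin has $|\rho_{uv}|>\varepsilon_N$ with another vertex. Integrating that spin first gives a factor $e^{-\eta_NN}$ and leaves a sum of the same kind with one spin fewer. By induction on the number of spins and Proposition 4(a), all such sums have bounded expectation on $\Omega_N$. So this part is negligible.

Proposition 4(c) and Lemma 9 now give
$$\mathbb E^\circ[\hat Y_N\hat Z_N^p;\Omega_N]\to\mathbb E[\hat Y\hat Z^p],\qquad p=0,1,2,\dots$$
The variable $\hat Z$ is dominated by a multiple of the $k$-th generation of a Poisson Galton–Watson process, and $\hat Y$ by a multiple of its $n$-th power. That generation has exponential moments. Hence $\mathbb E^\circ[\hat Y_Ng(\hat Z_N);\Omega_N]\to\mathbb E[\hat Yg(\hat Z)]$ for every bounded continuous $g$.

Step 3 lets us remove the cutoff. The total mass $Z_\infty$ of the cascade is positive and finite, as Step 5 confirms. Taking $g(z)=\max(z,\varepsilon)^{-n}$ and letting $\varepsilon\to0$ handles the normalization. We conclude that $Z_N/\mathcal Z_N$ converges in law to a constant multiple of $Z_\infty$, and that the data of $n$ Gibbs samples converge to those of $n$ samples from the normalized cascade. Both limits hold jointly with the root marks.

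**Step 5: the limit.** For a vertex of depth $j\le k$, put
$$\Psi_v=Q_j+\frac{G_v(\chi_j)}{m_{j+1}}+\sum_{i=j+1}^k\omega_iG_v(\chi_i),\qquad\tilde\tau_v=\tau_v+\Psi_v-\Psi_{v^-}.$$
Integrating over spins and $w$ and using (7.2), the weight of a vertex $u$ of depth $k$ is a constant times
$$e^{\Psi_o}\exp\sum_{o<v\le u}\tilde\tau_v .$$
In the variables $(\tilde\tau_v,X_v,G_v)$, the intensity of children is $e^{-m_j\tilde\tau}d\tilde\tau$ times a measure on marks. In this measure, $X_v$ is reweighted by $e^{m_j(Q_j-Q_{j-1})}$. The terms in $G_{v^-}$ cancel, so the remaining weight depends only on the increment $G_v-G_{v^-}$. By (7.2), the measure has a deterministic finite total mass.

Consequently the $\tilde\tau_v$ form an unnormalized Ruelle cascade with parameters $m_1,\dots,m_k$, independent of the marks. Its total mass is a constant multiple of $\mathcal S_{m_1}$. Thus
$$Z_\infty\overset d=\mathrm{const}\cdot e^{\Psi_o}\mathcal S_{m_1}.$$
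If $h=0$, then $\Psi_o=\sum_i\omega_iG_o(\chi_i)\sim\mathcal N(0,\mathsf v)$. If $h>0$, Lemma 5 only reweights the root marks, and it turns the law of $X_o$ into $\mathcal N(0,\Gamma_0)$. This proves Theorem 1.

Let $w_j=K_{j+1}^{-1}\bar X_j$. Under the reweighted kernel, completing the square shows that $w_j-w_{j-1}$ is independent of the past and is a centered Gaussian with covariance $(K_j^{-1}-K_{j+1}^{-1})/m_j$. Given all the marks, $w\sim\mathcal N(w_{k+1},K_{k+2}^{-1})$. Hence $w-w_k$ has covariance $K_{k+1}^{-1}$, while $w_0$ has covariance $K_1^{-1}\Gamma_0K_1^{-1}$. So the vectors $w^l$ have the law stated in Section 1.

Finally, $\sigma^l=x_{v^l_{k+1}}+N^{-1/2}w^l+O_{\mathbb P}(N^{-1})$. If two paths last meet at depth $i$, then
$$\sqrt N(R_{ll'}-q_i)=x_i\cdot(w^l+w^{l'})+\sum_{j,j'>i}\sqrt{\Delta_j\Delta_{j'}}\,\sqrt N\rho_{v^l_jv^{l'}_{j'}}+o_{\mathbb P}(1).$$
For $h>0$, likewise $\sqrt N(\sigma^l\cdot\mathbf n-\mu)=w^l\cdot\mathbf n$. This proves Theorem 2. ∎

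## 8. Every value of $k$ occurs

**Proposition 12.** For each $k\ge0$ there is a strictly $k$-RSB model with $h=0$ and all $\gamma_p>0$.

*Proof.* For $k=0$, take any such mixture with $\xi''(1)<1$. Suppose now that $\xi$ works for $k$, so that $f\le0$. Fix $q_k<t_0<t_1<1$.

Let $u_p(t)$ be $t^p$ minus the polynomial of degree at most $2k+1$, divisible by $t^2$, that matches the values and first derivatives of $t^p$ at $q_1,\dots,q_k$. Let $c_p$ be the largest $c$ such that $f+cu_p\le0$ on $[t_0,1)$. Evaluating at $t_1$ gives $c_p=O(t_1^{-p})$, so $c_pu_p\to0$ in $C^2[0,t_0]$.

For large $p$, the mixture $\xi+c_pu_p$ has positive coefficients, and $f+c_pu_p\le0$ on $[0,1)$. This function vanishes at $q_0,\dots,q_k$. Since $f\to-\infty$ at $1$, it also vanishes at some $q_{k+1}\in(t_0,1)$.

Subtract a small multiple of $t^2\prod_{j=1}^{k+1}(t-q_j)^2$ from the mixture. These $k+2$ points are now the only zeros, and all are nondegenerate maxima.

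Finally, move a small mass of $\nu$ to $q_{k+1}$. This changes $f$ by a function that is small in $C^2[0,1]$. Cancel its values and derivatives at $q_1,\dots,q_{k+1}$ by adding to the mixture a small polynomial divisible by $t^2$. By the characterization of the minimizer, the new model is strictly $(k+1)$-RSB. ∎

## References

1. J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.
2. J. Baik, J. O. Lee, Fluctuations of the free energy of the spherical Sherrington–Kirkpatrick model, *J. Stat. Phys.* 165 (2016).
3. D. Belius, J. Černý, S. Nakajima, M. Schmidt, Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field, arXiv:2104.06345.
4. G. Ben Arous, E. Subag, O. Zeitouni, Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime, arXiv:1804.10573.
5. A. Borodin, CLT for spectra of submatrices of Wigner random matrices II: stochastic evolution, *MSRI Publ.* 65 (2014).
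6. A. Bovier, I. Kurkova, Derrida's generalised random energy models 1, *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).
7. F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).
8. W.-K. Chen, The Aizenman–Sims–Starr scheme and Parisi formula for mixed $p$-spin spherical models, *Electron. J. Probab.* 18 (2013).
9. W.-K. Chen, A. Sen, Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models, *Comm. Math. Phys.* 350 (2017).
10. A. Dembo, E. Subag, Disordered Gibbs measures and Gaussian conditioning, arXiv:2409.19453.
11. F. Guerra, F. L. Toninelli, Central limit theorem for fluctuations in the high temperature region of the Sherrington–Kirkpatrick spin glass model, arXiv:cond-mat/0201092.
12. B. Huang, M. Sellke, A constructive proof of the spherical Parisi formula, arXiv:2311.15495.
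13. K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, *Duke Math. J.* 91 (1998).
14. B. Landon, P. Sosoe, Fluctuations of the overlap at low temperature in the 2-spin spherical SK model, arXiv:1905.03317.
15. D. Panchenko, Cavity method in the spherical Sherrington–Kirkpatrick model, arXiv preprint, 2006.
16. D. Panchenko, A note on Talagrand's positivity principle, *Electron. Commun. Probab.* 12 (2007).
17. D. Panchenko, *The Sherrington–Kirkpatrick Model*, Springer, 2013. (The cascades originate in [18].)
18. D. Ruelle, A mathematical reformulation of Derrida's REM and GREM, *Comm. Math. Phys.* 108 (1987).
19. E. Subag, The geometry of the Gibbs measure of pure spherical spin glasses, *Invent. Math.* 210 (2017).
20. E. Subag, Free energy landscapes in spherical spin glasses, *Duke Math. J.* 173 (2024).
21. E. Subag, Geometry of spherical spin glasses, arXiv:2601.15966.
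22. E. Subag, O. Zeitouni, The extremal process of critical points of the pure $p$-spin spherical spin glass model, *Probab. Theory Related Fields* 168 (2017).
23. M. Talagrand, Free energy of the spherical mean field model, *Probab. Theory Related Fields* 134 (2006).
24. A quantitative replica-symmetric bound for Sherrington–Kirkpatrick model in the entire de Almeida–Thouless region, arXiv:2608.23413.
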